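\documentclass[a4paper]{amsart}

\title{Fat minors and the limits of planar rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\newtheorem{alphcor}[alphtheorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\begin{abstract}
We prove that a finitely generated group is either virtually planar or contains arbitrarily fat countable cliques as minors. Likewise, an accessible, connected, locally finite, quasi-transitive graph either contains such minors or is quasi-isometric to a planar graph. This settles a conjecture of Georgakopoulos and Papasoglu for all finitely generated groups, where it was previously known for finitely presented groups.

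We also construct a cubic vertex-transitive graph, quasi-isometric to a finitely generated group, which can be drawn with at most two crossings on each edge but is not quasi-isometric to any planar graph. This disproves the $k$-planar conjecture.
\end{abstract}

\maketitle

\section{Introduction}

A finitely generated group is \emph{virtually planar} if it has a finite-index subgroup with a planar Cayley graph. This property can be recognised from very little geometric information. The work of Mess, together with the convergence group theorem \cite{Tuk,Gab,CJ}, shows that a group quasi-isometric to a complete Riemannian plane is virtually a surface group; see also \cite{Bow}. MacManus \cite{MacA} proved that a quasi-isometry to any planar graph forces virtual planarity.

Planarity can in turn be weakened to minor exclusion. Thomassen \cite{Tho} found the countable clique $K_\omega$ as a minor of every non-planar, one-ended, locally finite, vertex-transitive graph, and Esperet, Giocanti, and Legrand-Duchesne \cite{EGL} described the locally finite quasi-transitive graphs which exclude it. Most recently, MacManus \cite[Thm.~A, Cor.~B]{MacM} showed that a connected, locally finite, quasi-transitive graph which is quasi-isometric to a graph excluding $K_\omega$ is quasi-isometric to a planar graph, so that a finitely generated group with this property is virtually planar.

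Our first aim is to dispense with the auxiliary graph in this theorem. A minor is \emph{$r$-fat} if its non-incident pieces are at least $r$ apart, and an \emph{asymptotic minor} is a graph which occurs as an $r$-fat minor for every $r$. Georgakopoulos and Papasoglu proposed the following; we use the formulation of \cite{MacF}.

\begin{conjecture}[{\cite[Conj.~9.3]{GP}}]\label{conj:GP}
A connected, locally finite, quasi-transitive graph is either quasi-isometric to a planar graph or has every finite graph as an asymptotic minor.
\end{conjecture}

This is not a formal consequence of \cite{MacM}. By work of Albrechtsen--Davies \cite{AD}, a graph can exclude a finite asymptotic minor without being quasi-isometric to any graph which excludes a finite minor. MacManus \cite{MacF} proved the conjecture for Cayley graphs of finitely presented groups. For general one-ended quasi-transitive graphs, Albrechtsen--Hamann \cite{AH} showed that the half-grid is always an asymptotic minor. Adapting their terminology, we call a $K_\omega$ minor \emph{ultra-fat} if, for every $r$, it becomes $r$-fat after finitely many vertices of $K_\omega$ are discarded. Our main theorem is as follows.

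\begin{restatable}{alphtheorem}{main}\label{thm:main}
Let $\Gamma$ be a connected, locally finite, quasi-transitive graph which is accessible or is quasi-isometric to a finitely generated group. Then $\Gamma$ is quasi-isometric to a planar graph if and only if it has no ultra-fat $K_\omega$ minor.
\end{restatable}

The theorem applies to every one-ended quasi-transitive graph, where it is a coarse form of Thomassen's theorem. It also applies to every finitely generated group, accessible or not.

\begin{alphcor}\label{cor:groups}
Let $G$ be a finitely generated group with Cayley graph $\Gamma$. The following are equivalent:
\begin{enumerate}
\item $G$ is virtually planar.
\item $K_5$ is not an asymptotic minor of $\Gamma$.
\item Some finite graph is not an asymptotic minor of $\Gamma$.
\item For some $r$, the graph $\Gamma$ has no $r$-fat $K_\omega$ minor.
\end{enumerate}
\end{alphcor}

This removes finite presentability from \cite[Thm.~A]{MacF}. Since ultra-fat minors survive quasi-isometries, it also strengthens \cite[Cor.~B]{MacM}, and Theorem~\ref{thm:main} strengthens \cite[Thm.~A]{MacM} for all the graphs to which it applies.

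Our second aim is to show that a different weakening of planarity is not rigid. A graph is \emph{$k$-planar} if it has a drawing in the plane with at most $k$ crossings on each edge, and \emph{almost planar} if it is $k$-planar for some $k$. For connected graphs of bounded degree, this is equivalent to admitting a regular map, that is, a Lipschitz and bounded-to-one map, into a planar graph of bounded degree \cite{BS}. The \emph{$k$-planar conjecture} (\cite[Prob.~9.4]{GP}, \cite[Conj.~6.1]{EG}) predicts that connected, locally finite, quasi-transitive, almost planar graphs are quasi-isometric to planar graphs. Mackay, MacManus, and Spriano \cite{MMS} proved this for coarsely simply connected graphs, and hence for finitely presented groups. It is false in general.

\begin{restatable}{alphtheorem}{counter}\label{thm:counter}
There is a connected, cubic, $2$-planar graph which is not quasi-isometric to any planar graph, and on which a finitely generated inaccessible group acts vertex-transitively with finite stabilisers.
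\end{restatable}

Theorem~\ref{thm:counter} also refutes \cite[Conj.~1.1]{MacM}, shows that finite presentability cannot be dropped from \cite[Cor.~E]{MacM}, and answers the question in \cite[\S1.3]{MMS} of whether an almost planar quasi-transitive graph can be inaccessible.

Two cases are left open. We do not prove Conjecture~\ref{conj:GP} for inaccessible graphs which are not quasi-isometric to any finitely generated group, and for these we do not improve on \cite[Thm.~A]{MacM}. We also do not decide the $k$-planar conjecture for one-ended graphs.

\subsection{Outline}

For one-ended graphs, we use a coarse version of the ray graphs and the pebble game of Bowler et al.\ \cite{BEE}. If there is no ultra-fat clique, then a large family of diverging rays is arranged, with few exceptions, along a path. We apply this to independent random walks, which diverge unless the graph has polynomial growth. Exchangeability removes the exceptions, and the walks acquire a circular order. The automorphism group acts on the resulting circle as a convergence group. Disjoint random walks were used to study boundaries of planar graphs by Benjamini--Curien--Georgakopoulos \cite{BCG}, and the route from a circular order to a Fuchsian group is familiar from \cite{Bow}.

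An inaccessible group contains an infinite abelian torsion subgroup, by theorems of Dunwoody and Hall--Kulatilaka. We build a clique from the translates of one ray under this subgroup. These translates may come close to each other again and again, so the branch sets have to keep changing from one translate to another. A linear-algebraic strategy allows each to avoid all of its predecessors.

The group in Theorem~\ref{thm:counter} is the limit of a folding sequence, in the manner of Dunwoody \cite{DunF,DunG}, in which each step closes up very long cycles. We draw its graph recursively, using the length of these cycles to spread out the crossings.

\section{Preliminaries}

This section fixes our conventions and states the results which we quote.

\subsection{Graphs and fat minors}

Connected graphs carry their path metrics, and Cayley graphs are taken with respect to finite generating sets. We write $B(S,r)$ for the closed $r$-neighbourhood of $S$, and $v(r)$ for the largest size of an $r$-ball in the graph at hand. A graph is \emph{quasi-transitive} if $\Aut(\Gamma)$ has finitely many orbits of vertices, and \emph{quasi-planar} if it is quasi-isometric to a planar graph. A \emph{coarse embedding} is a Lipschitz map $f$ such that $d(f(x),f(y))\to\infty$ uniformly as $d(x,y)\to\infty$. Quasi-isometric embeddings and inclusions of finitely generated subgroups are examples.

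\begin{definition}[Fat minor]
A \emph{model} of a graph $J$ in $\Gamma$ consists of nonempty connected subgraphs $V_i$ for $i\in V(J)$, called \emph{branch sets}, and $L_{ij}$ for $ij\in E(J)$, called \emph{links}, such that $L_{ij}$ meets $V_i$ and $V_j$. It is an \emph{$r$-fat minor} if any two of these subgraphs are at distance at least $r$, except for a link and one of its two branch sets. A model of $K_\omega$, with vertex set $\{1,2,\ldots\}$, is an \emph{ultra-fat minor} if for every $r$ there is $n$ such that its restriction to $\{n,n+1,\ldots\}$ is $r$-fat.
\end{definition}

Replacing each link by a path inside it recovers the usual definition.

\begin{lemma}\label{lem:monotone}
Suppose that $\Gamma$ coarsely embeds in a connected graph $\Lambda$. Asymptotic minors and ultra-fat $K_\omega$ minors pass from $\Gamma$ to $\Lambda$. In particular, a quasi-planar graph has no asymptotic $K_5$ minor and no ultra-fat $K_\omega$ minor.
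\end{lemma}

\begin{proof}
If the embedding is $c$-Lipschitz, replace every branch set and link by the subgraph induced on the $c$-neighbourhood of its image.
\end{proof}

\subsection{Ends and accessibility}

A connected locally finite graph is \emph{accessible} if, for some $k$, any two of its ends are separated by at most $k$ edges. For Cayley graphs this agrees with accessibility of the group \cite{TW}. An accessible quasi-transitive graph has a canonical tree-decomposition into finite and one-ended parts, and it is quasi-planar when all the parts are. We need this in the following form.

\begin{proposition}[{\cite[\S2.4, Lem.~5.2]{MacM}}]\label{prop:parts}
Let $\Gamma$ be connected, locally finite, quasi-transitive, and accessible. If $\Gamma$ is not quasi-planar, then it has a connected, one-ended, quasi-transitive, quasi-isometrically embedded subgraph which is not quasi-planar.
\end{proposition}

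A group is \emph{locally finite} if its finitely generated subgroups are finite.

\begin{theorem}[{\cite[\S1, Thm.~4.5]{DunF}}]\label{thm:dunwoody}
Every finitely generated inaccessible group has an infinite locally finite subgroup.
\end{theorem}

\begin{theorem}[\cite{HK,Kar}]\label{thm:HK}
Every infinite locally finite group has an infinite abelian subgroup.
\end{theorem}

\subsection{Random walks and convergence groups}

Let $p_n(x,y)$ denote the transition probabilities of simple random walk. A quasi-transitive graph whose growth is not at least of order $n^5$ is quasi-isometric to a nilpotent group, by the theorems of Gromov and Trofimov. Growth of at least this order gives an isoperimetric inequality, and with it the heat kernel bound of Varopoulos. Thus we have the following alternative.

\begin{theorem}[{see \cite[\S\S4--5, 14]{Woe}}]\label{thm:heat}
Let $\Gamma$ be connected, locally finite, and quasi-transitive. Either $\Gamma$ is quasi-isometric to a finitely generated nilpotent group, or there is $C$ such that
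\begin{equation}\label{eq:heat}
p_n(x,y)\leq C(n+1)^{-5/2}\qquad\text{for all }n,x,y.
\end{equation}
\end{theorem}

\begin{theorem}[\cite{Tuk,Gab,CJ}]\label{thm:convergence}
Let $G$ be a group of orientation-preserving homeomorphisms of $S^1$. Suppose that every sequence of distinct elements has a subsequence which, for some $a,b\in S^1$, converges to $b$ locally uniformly on $S^1\setminus\{a\}$. Then $G$ is conjugate to a Fuchsian group.
\end{theorem}

A finitely generated Fuchsian group is virtually free or virtually a closed surface group, and so it is quasi-planar.

\section{Shunting between rays}\label{sec:rays}

In this section $\Gamma$ is a connected, locally finite, one-ended graph with a base vertex $o$. We give a criterion for $\Gamma$ to contain an ultra-fat clique, and describe what happens when the criterion fails.

A walk $X=(X_0,X_1,\ldots)$ is \emph{proper} if it visits each vertex finitely often. Two proper walks $X,Y$ \emph{diverge} if, for every $r$, only finitely many pairs $(m,n)$ satisfy $d(X_m,Y_n)\leq r$. A \emph{fan} is a set of pairwise diverging proper walks.

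For a finite fan $\cS$, let $N_r(\cS)$ be the $r$-neighbourhood of the union of $o$ and the walks in $\cS$. A proper walk which diverges from the members of $\cS$ has a tail in exactly one component of $\Gamma-N_r(\cS)$. We say that $\cS$ \emph{separates} two such walks if these components differ for some $r$, and hence for all larger $r$. This relation does not depend on $o$ or on initial segments of the walks, and it is invariant under $\Aut(\Gamma)$. As $\Gamma$ has one end, the empty set separates nothing.

\begin{definition}[Ray graph]
The \emph{ray graph} $R(\cF)$ of a finite fan $\cF$ has vertex set $\cF$, and distinct walks $X,Y$ are adjacent if $\cF\setminus\{X,Y\}$ does not separate them.
\end{definition}

\begin{lemma}\label{lem:ray-graph}
Let $\cF$ be a finite fan, let $\cS\subseteq\cF$, and let $X,Y\in\cF\setminus\cS$. Then $\cS$ separates $X$ from $Y$ if and only if they lie in different components of $R(\cF)-\cS$. In particular, $R(\cF)$ is connected.
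\end{lemma}

\begin{proof}
Not being separated by $\cS$ is an equivalence relation on $\cF\setminus\cS$ which contains every edge of $R(\cF)-\cS$. This proves one implication.

Conversely, suppose that $\cS$ does not separate $X$ from $Y$. Choose $r$ witnessing every non-edge of $R(\cF)$. By divergence, there is $s\geq r$ such that, for each $Z\in\cF$, every vertex of $B(Z,r)\setminus B(o,s)$ lies in the component of $\Gamma-N_r(\cF\setminus\{Z\})$ which contains a tail of $Z$. Take a path from $X$ to $Y$ in $\Gamma-N_s(\cS)$, and list in order those of its vertices which lie in some $B(Z,r)$. Each lies in exactly one such set, and the corresponding $Z$ is not in $\cS$. If consecutive entries correspond to $Z\neq Z'$, then the subpath between them shows that tails of $Z$ and $Z'$ are connected outside $N_r(\cF\setminus\{Z,Z'\})$. Thus $ZZ'$ is an edge, and we obtain a walk from $X$ to $Y$ in $R(\cF)-\cS$.
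\end{proof}

Consequently, if $\cF'\subseteq\cF$, then two walks are adjacent in $R(\cF')$ exactly when they are joined in $R(\cF)$ by a path with no interior vertex in $\cF'$.

\begin{definition}[Siding]
An \emph{$m$-siding} in a graph consists of an edge $vw$ and disjoint sets $A,B$ of $m$ vertices each, containing neither $v$ nor $w$, such that $A\cup\{v\}$ and $B\cup\{v\}$ induce connected subgraphs.
\end{definition}

\begin{proposition}\label{prop:sidings}
Let $\cR$ be a fan in $\Gamma$. Suppose that, for every $m$, the ray graph of some finite subset of $\cR$ has an $m$-siding. Then $\Gamma$ has an ultra-fat $K_\omega$ minor.
\end{proposition}

\begin{proof}
The idea is to move pebbles between the walks and let their trajectories be the branch sets. In a finite graph with pebbles on distinct vertices, a move slides one pebble along an edge to an empty vertex. We use two facts about this game.

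First, in a connected graph the occupied set can be changed to any other set of the same size. Indeed, shifting the pebbles along a path from an occupied vertex to an empty one exchanges just these two vertices. Second, if $m$ pebbles occupy the set $A$ of an $m$-siding, then any two of them can be made adjacent. Take spanning trees of $A\cup\{v\}$ and $B\cup\{v\}$ rooted at $v$, and move the pebbles through $v$ one at a time, emptying the first tree from its root and filling the second from its leaves. Divert the first of the two chosen pebbles to $w$, and stop when the second reaches $v$.

We now work in stages. During stage $n$, pebbles $1,\ldots,n$ occupy distinct members of $\cR$. Pebble $i$ comes with a finite connected subgraph $V_i$ and a tail $T_i$ of its current walk which starts in $V_i$. Put $W_i:=V_i\cup T_i$. The stage begins by placing pebble $n$ on an unoccupied walk. We choose $T_n$ at distance at least $n$ from the other $W_i$ and from the finitely many finite links built so far, and let $V_n$ be its first vertex.

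Suppose that pebble $i$ is on $X$, and that $XY$ is an edge of $R(\cF)$ for some finite $\cF\subseteq\cR$ containing all occupied walks. Put $\cS:=\cF\setminus\{X,Y\}$. For large $r$, the set $N_r(\cS)$ contains the $n$-neighbourhood of every existing link, and of $W_l$ for every pebble $l$ on a member of $\cS$. Outside this set we can find a path $P$ from $T_i$ to $Y$, followed by an arbitrarily late tail $T$ of $Y$.
\begin{itemize}
\item If $Y$ is unoccupied, we may move pebble $i$ to $Y$. We add to $V_i$ the segment of $T_i$ leading to $P$ and the path $P$, and replace $T_i$ by $T$.
\item If $Y$ carries pebble $j$, we may take $T\subseteq T_j$ and set $L_{ij}:=P$. We extend $V_i$ and $V_j$ along $T_i$ and $T_j$ until they meet $P$.
\end{itemize}

Choose $\cF$ so that $R(\cF)$ has an $n$-siding. For each $i<n$ in turn, gather the pebbles on $A$ by playing in the ray graph of the union of $\cF$ and the occupied walks. Then make $i$ and $n$ adjacent by playing in $R(\cF)$, and build $L_{in}$. This completes stage $n$.

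Everything added to a set $W_i$ or a link during stage $n$ is at distance at least $n$ from the current sets it is required to avoid. The subgraphs $V_i\subseteq W_i$ only grow, and anything involving the index $n$ is first created at stage $n$ or later. In the limit, the restriction of our model to $\{n,n+1,\ldots\}$ is therefore $n$-fat.
\end{proof}

Graphs without sidings are almost paths; compare \cite{BEE}.

\begin{lemma}\label{lem:bare-path}
Let $H$ be a finite connected graph with more than $8m$ vertices and no $m$-siding. Then $H$ has a path which misses at most $8m$ vertices, and all of whose vertices have degree two in $H$.
\end{lemma}

\begin{proof}
Take a spanning tree $T$, and call an edge of $T$ \emph{central} if it has more than $2m$ vertices on each side. If there were no central edge, then for some $v$ every component of $T-v$ would have at most $2m$ vertices, and grouping these components would give an $m$-siding.

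Let $v$ be an end of a central edge. The component of $T-v$ across this edge has at least $m$ vertices, and the others have at least $2m$ in total. If there were two or more others, we could take $w$ in the smallest and find an $m$-siding. So $v$ has degree two in $T$. Every edge between two central edges is central, so the central edges form a path $Q$, with at most $2m$ vertices beyond each end.

Let $v\in Q$ be at distance at least $2m$ along $Q$ from both ends, and suppose that $v$ has a third neighbour $u$ in $H$. If $u$ is not within $m$ steps of $v$ along $Q$, take $w=u$ and let $A,B$ be the $m$ vertices on either side of $v$. Otherwise, say that $u$ is to the right of $v$. Take $w$ to be the right neighbour of $v$, take $A$ to the left of $v$, and take $B$ to run rightwards from $u$. Both cases give an $m$-siding. Hence we may trim $2m$ vertices from each end of $Q$ to obtain the required path.
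\end{proof}

\section{Recovering the circle}\label{sec:circle}

In this section we prove Theorem~\ref{thm:main} for one-ended graphs.

\begin{theorem}\label{thm:one-ended}
A connected, locally finite, quasi-transitive, one-ended graph with no ultra-fat $K_\omega$ minor is quasi-planar.
\end{theorem}

We first dispose of polynomial growth.

\begin{lemma}\label{lem:nilpotent}
A finitely generated nilpotent group is quasi-planar or has an ultra-fat $K_\omega$ minor.
\end{lemma}

\begin{proof}
Passing to finite index, we may assume that the group is torsion-free and is not abelian of rank at most two. It then contains elements $a,b,z$ such that $z$ is central of infinite order and $\langle a,b,z\rangle/\langle z\rangle$ is free abelian on $a,b$. This is clear in the abelian case. Otherwise, take a non-central $a$ in the second term of the upper central series, and $b$ with $z:=[a,b]\neq1$.

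Let $\Lambda$ be the product of an infinite tripod and $\Z$, so that $\Lambda$ consists of three half-grids glued along their boundaries. Map its pages to the sets $\{s^iz^j:i\geq0,\ j\in\Z\}$ for $s=a,a^{-1},b$. This is a coarse embedding into $\langle a,b,z\rangle$. Indeed, a bound on the length of $s^{-i}t^kz^{l-j}$ bounds the distance in the tripod, by projection to $\Z^2$, and then bounds $|l-j|$.

In each page of the one-ended graph $\Lambda$, take lattice rays of slopes $j/i=1,2,\ldots$. These form a fan. In the ray graph of those of slope at most $m$, consecutive slopes in a page are adjacent, and so are the steepest rays of different pages. For $m\geq2$ this gives an $m$-siding, with $v,w$ in one page and $A,B$ in the other two. Now apply Proposition~\ref{prop:sidings} and Lemma~\ref{lem:monotone}.
\end{proof}

For the rest of this section, let $\Gamma$ satisfy the hypotheses of Theorem~\ref{thm:one-ended}. By Theorem~\ref{thm:heat} and Lemma~\ref{lem:nilpotent}, we may assume \eqref{eq:heat}. Let $\PP_x$ be the law of simple random walk from $x$, and fix a probability measure $\PP=\sum_xc_x\PP_x$ with all $c_x>0$. A \emph{sample} is a finite or infinite sequence of independent walks with law $\PP$. Almost sure statements about finite samples remain true for independent walks from any prescribed vertices, and for the image of a sample under an automorphism.

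\begin{lemma}\label{lem:diverge}
Independent simple random walks $X,Y$ from $x,y$ are almost surely proper and diverge. For fixed $r$, the probability that they come within distance $r$ of each other tends to zero as $d(x,y)\to\infty$.
\end{lemma}

\begin{proof}
The bound \eqref{eq:heat} is summable, so the walks are proper. Conditioning on the walk which has taken fewer steps, we see that $d(X_m,Y_n)\leq r$ has probability at most $Cv(r)(1+\max\{m,n\})^{-5/2}$. This is summable over $(m,n)$, and the event is impossible unless $m+n\geq d(x,y)-r$.
\end{proof}

\begin{lemma}\label{lem:path-or-cycle}
The ray graph of a finite sample is almost surely a path or a cycle.
\end{lemma}

\begin{proof}
An infinite sample $X^1,X^2,\ldots$ is almost surely a fan. By Proposition~\ref{prop:sidings}, there is a random finite $m$ such that no finite subset of it has an $m$-siding in its ray graph. Choose $n$ of the first $N$ walks uniformly at random. Given the sample, with probability at least $1-8mn/N$ they all lie on the path which Lemma~\ref{lem:bare-path} provides in $R(\{X^1,\ldots,X^N\})$. In that case their own ray graph has maximum degree at most two, by Lemma~\ref{lem:ray-graph}. The chosen walks form a sample of size $n$ for every $N$, so the result follows on letting $N\to\infty$.
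\end{proof}

When the ray graph is a path, close it up to a cycle. By Lemma~\ref{lem:ray-graph}, these cycles are compatible with passing to subsets. A sample therefore almost surely carries a circular order, defined up to reversal. It depends measurably on the walks, ignores their initial segments, and is preserved by automorphisms. We next realise it in the circle $S^1=\mathbb R/\Z$.

\begin{lemma}\label{lem:theta}
There is a measurable map $\theta$ from walks to $S^1$ with the following properties.
\begin{enumerate}
\item On a sample, $\theta$ is almost surely injective and induces the circular order.
\item Each measure $\nu_x:=\theta_*\PP_x$ is equivalent to Lebesgue measure.
\item There is a homomorphism $g\mapsto\bar g$ from $\Aut(\Gamma)$ to $\operatorname{Homeo}(S^1)$ such that $\theta(gX)=\bar g\,\theta(X)$ almost surely. In particular, $\bar g_*\nu_x=\nu_{gx}$.
\end{enumerate}
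\end{lemma}

\begin{proof}
Take three further independent walks $U,V,W$. Cutting the circular order at $U$ and orienting it so that $V$ precedes $W$ defines a relation $X\prec Y$, which is a measurable function of these five walks. By Fubini's theorem, we may fix $U,V,W$ so that $\prec$ is almost surely a linear order on a sample, inducing its circular order. Put $\theta(X):=\PP\{Y:Y\prec X\}$.

By the law of large numbers, $\theta(X^i)$ is almost surely the limiting proportion of $X^1,\ldots,X^N$ which precede $X^i$. Hence $\theta$ is monotone on the sample. The rank of $X^1$ among the first $N$ walks is uniformly distributed, so $\theta(X^1)$ is uniform on $[0,1]$. There are thus no ties, which proves (1). Since $\theta$ ignores initial segments, $\nu_x$ is the average of $\nu_y$ over the neighbours $y$ of $x$. All the $\nu_x$ are therefore equivalent to each other and to $\sum_xc_x\nu_x$, which is Lebesgue measure. This proves (2).

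For $g\in\Aut(\Gamma)$, the map $\theta(X^i)\mapsto\theta(gX^i)$ is almost surely a bijection between dense subsets of $S^1$ which preserves or reverses the circular order. It extends to a homeomorphism $\bar g$. The graph of $\bar g$ is almost surely the support of the law of $(\theta(X),\theta(gX))$, so $\bar g$ does not depend on the sample. The identity in (3) determines $\bar g$, and it follows that $g\mapsto\bar g$ is a homomorphism.
\end{proof}

The following lemma is the source of the convergence property.

\begin{lemma}\label{lem:concentration}
If $x_n\to\infty$ in $\Gamma$, then every weak limit point of $(\nu_{x_n})$ is a point mass.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$, and let $Y,Y'$ be independent walks from $x$. It suffices to show that $d(\theta(Y),\theta(Y'))\leq\varepsilon$ with probability tending to one as $x\to\infty$.

Let $\cF$ consist of $n\geq4$ further independent walks from $o$, labelled $X^i$, $i\in\Z/n\Z$, in circular order. Let $r$ be the least radius witnessing all separations among the members of $\cF$. Note that $r$ depends only on $\cF$. Suppose that
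\begin{enumerate}
\item[(a)] the points $\theta(X^i)$ cut $S^1$ into arcs of length at most $\varepsilon/3$, and
\item[(b)] the walks $Y$ and $Y'$ avoid $N_r(\cF)$.
\end{enumerate}
In $R(\cF\cup\{Y\})$, the walk $Y$ is adjacent to some $X^i$. They are consecutive in the circular order, so $d(\theta(Y),\theta(X^i))\leq\varepsilon/3$. Choose $X^j$ for $Y'$ in the same way. If $j\notin\{i-1,i,i+1\}$, then $\cS:=\{X^{i-1},X^{i+1}\}$ separates $X^i$ from $X^j$ by Lemma~\ref{lem:ray-graph}, and it does so at radius $r$. But $\cS$ separates neither $X^i$ from $Y$ nor $X^j$ from $Y'$, and $Y\cup Y'$ is connected and avoids $N_r(\cS)$. This is impossible, so $d(\theta(Y),\theta(Y'))\leq\varepsilon$.

As $\nu_o$ has full support, the probability of (a) tends to one with $n$. For fixed $n$, the law of $r$ does not depend on $x$, so Lemma~\ref{lem:diverge} shows that the probability of (b) tends to one as $x\to\infty$.
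\end{proof}

We can now prove the main result of this section.

\begin{proof}[Proof of Theorem~\ref{thm:one-ended}]
Let $\bar G$ and $N$ be the image and kernel of $g\mapsto\bar g$. We first show that the stabiliser $G_x$ of a vertex has finite image. It preserves $\nu_x$, so it acts by isometries once $S^1$ is parametrised by $\nu_x$. Under $\PP_x$, the map $\theta$ is a limit in probability of functions of finitely many steps. Hence, if $r$ is large, every $g$ fixing $B(x,r)$ pointwise has mean displacement
\[
\int d(\bar g\alpha,\alpha)\,d\nu_x(\alpha)=\int d(\theta(gX),\theta(X))\,d\PP_x(X)<\tfrac14 .
\]
Every nontrivial group of isometries of $\mathbb R/\Z$ contains an element of mean displacement at least $1/4$. Thus the pointwise stabiliser of $B(x,r)$, which has finite index in $G_x$, lies in $N$.

The measure $\nu_x$ is non-atomic and constant along each $N$-orbit, so these orbits are finite by Lemma~\ref{lem:concentration}. Since $N$ is normal and $\Gamma$ is quasi-transitive, they have bounded diameter. Therefore $\Gamma$ is quasi-isometric to the locally finite graph $N\backslash\Gamma$, on which $\bar G$ acts with finitely many orbits and finite stabilisers. By the \v Svarc--Milnor lemma, $\bar G$ is finitely generated and quasi-isometric to $\Gamma$.

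Finally, let $\bar g_n$ be distinct elements of $\bar G$. Then $g_no\to\infty$, so along a subsequence $(\bar g_n)_*\nu_o$ converges to the point mass at some $b$. Choose open arcs $I_n$ shrinking to $b$ such that $\nu_o(\bar g_n^{-1}I_n)\to1$. The complements of the arcs $\bar g_n^{-1}I_n$ have lengths tending to zero, since $\nu_o$ has full support. Along a further subsequence they converge to a point $a$, and then $\bar g_n\to b$ locally uniformly away from $a$. By Theorem~\ref{thm:convergence}, a subgroup of index at most two in $\bar G$ is Fuchsian. Hence $\Gamma$ is quasi-planar.
\end{proof}

\section{Exploiting torsion}\label{sec:torsion}

The goal of this section is the following theorem, which will complete the proof of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:torsion}
If a finitely generated group $G$ has an infinite locally finite subgroup, then every Cayley graph $\Gamma$ of $G$ has an ultra-fat $K_\omega$ minor.
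\end{theorem}

By Theorem~\ref{thm:HK}, there is an infinite abelian torsion subgroup $D\leq G$. If it has infinitely many elements of some prime order $p$, replace it by the subgroup they generate. Thus $D$ is either a vector space over $\mathbb F_p$, or has finitely many elements of each order. We write $D$ additively, and denote its free action on $V(\Gamma)$ by $g\cdot x$. Fix a vertex $o$ and define the \emph{height} $h(x):=d(x,D\cdot o)$. This function is $D$-invariant and $1$-Lipschitz, and each level set consists of finitely many orbits.

\begin{lemma}\label{lem:ray}
There is a ray $\rho$ such that, for every $t$, we have $h(\rho(t))=t$ and the component of $\{h\geq t\}$ containing $\rho(t)$ has infinite stabiliser in $D$.
\end{lemma}

\begin{proof}
Let $C$ be a component of $\{h\geq t\}$ with infinite stabiliser $D'$. Suppose that every component of $C\cap\{h\geq t+1\}$ has finite stabiliser. Each of them then has finitely many vertices of height $t+1$. Contracting them turns $C$ into a connected locally finite graph on which $D'$ acts with finitely many orbits and finite stabilisers. So $D'$ is finitely generated, and therefore finite, a contradiction.

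We thus obtain components $\Gamma=C_0\supseteq C_1\supseteq\cdots$ of the sets $\{h\geq t\}$, all with infinite stabilisers. A shortest path from $D\cdot o$ to $C_t$ has its vertex of height $u$ in $C_u$ for every $u\leq t$. Translate these paths to start at $o$, and let $\rho$ be a subsequential limit.
\end{proof}

Write $[g,t]:=g\cdot\rho(t)$, and put
\[
S_r(t):=\{s\in D: d([0,t],[s,u])\leq r\text{ for some }u\},\qquad S_r:=\bigcup_{t\geq0}S_r(t).
\]
Note that $|S_r(t)|\leq v(r)$, and that necessarily $|u-t|\leq r$ in its definition.

Our branch sets will run upwards along translates of $\rho$. To join two of them, we connect them by an arbitrary finite subgraph $\pi$, and push $\pi$ out of the way with an element $s\in D$. We then follow the $s$-translates of the two branch sets upwards until we can cross back. We begin with the case where this needs no evasive action.

\begin{lemma}\label{lem:finite-case}
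If every $S_r$ is finite, then $\Gamma$ has an ultra-fat $K_\omega$ minor.
\end{lemma}

\begin{proof}
Let $Z,Z'$ be finite unions of vertices and translates of $\rho$. By hypothesis, only finitely many translates of $Z'$ come within any given distance of $Z$. At stage $n$ we may therefore choose $V_n:=g_n\cdot\rho$ at distance at least $2n$ from all earlier branch sets and from the finite links built so far. We now build $L_{in}$ for each $i<n$ in turn.

Choose $t$ exceeding the heights of all earlier links by $n$, and a path $\pi$ from $[g_i,t]$ to $[g_n,t]$. Let $F\leq D$ be a finite subgroup containing $g_1,\ldots,g_n$, the set $S_n$, and every $s$ for which $s\cdot(\pi\cup V_i\cup V_n)$ comes within distance $n$ of an existing branch set or link.

By Lemma~\ref{lem:ray}, there is a path in $\{h\geq t+n\}$ from $\rho$ to $s\cdot\rho$ for some $s\notin F$. Take its last vertex within distance $n$ of $F\cdot\rho$, and replace the part before this vertex by a shortest path from $F\cdot\rho$. After translating by an element of $F$ and renaming $s$, we have a path $\lambda\subseteq\{h\geq t\}$ from $\rho$ to $s\cdot\rho$, with $s\notin F$, such that every $x\in\lambda$ satisfies
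\[
d(x,F\cdot\rho)>n\qquad\text{or}\qquad d(x,F\cdot\rho)=d(x,\rho).
\]
Let $L_{in}$ be the union of $g_i\cdot\lambda$, $g_n\cdot\lambda$, $s\cdot\pi$, and finite segments of $s\cdot V_i$ and $s\cdot V_n$ connecting these.

By the choice of $t$ and $F$, this link is at distance at least $n$ from the earlier links. Let $l\leq n$ be different from $i$ and $n$. A vertex $x\in L_{in}$ with $d(x,V_l)\leq n$ lies on $g_j\cdot\lambda$ for some $j\in\{i,n\}$, and then $d(x,V_j)\leq d(x,V_l)$. Hence $d(x,V_l)\geq d(V_j,V_l)/2\geq i$. The resulting model is ultra-fat.
\end{proof}

When some $S_r$ is infinite, it may happen that any two translates of $\rho$ come close infinitely often. The next lemma tells a branch set how to change translates. The entries of a list should be thought of as its positions relative to finitely many moving obstacles.

\begin{lemma}\label{lem:evasion}
Let $H_0,H_1,\ldots$ be finite subspaces of an $\mathbb F_p$-vector space whose sum is infinite, and let $d\geq1$. We can declare certain finite lists of vectors to be \emph{safe at time $t$} so that the following hold.
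\begin{enumerate}
\item If $\dim(H_t+\cdots+H_u)\leq d$, then no entry of a list which is safe at time $t$ lies in $H_t+\cdots+H_u$.
\item If $(a_i)$ is safe at time $t$ and $b_i\in H_t$ for each $i$, then there is $b\in H_t$ such that $(a_i+b-b_i)$ is safe at time $t+1$.
\item The empty list is safe, as are sublists of safe lists. For all $t,k$ there is a finite set $X$ such that appending vectors outside $X$ preserves safety at time $t$, provided that the resulting list has at most $k$ entries.
\end{enumerate}
\end{lemma}

\begin{proof}
Concatenate bases of $H_0,H_1,\ldots$ into one sequence $s_1,s_2,\ldots$. Call a list \emph{$q$-safe} if, for every $u\geq q$, the space $U_u:=\langle s_q,\ldots,s_u\rangle$ contains at most $\max\{0,\dim U_u-d\}$ of its entries. It is safe at time $t$ if it is $q$-safe, where $s_q$ is the first vector contributed by $H_t,H_{t+1},\ldots$. Then (1) is immediate, and in (3) we take $X$ to be a space $U_u$ of dimension $d+k$.

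Adding multiples of $s_q$ to individual entries does not affect $q$-safety. By treating the basis vectors of $H_t$ one at a time, we therefore reduce (2) to the following claim: if $(a_i)$ is $q$-safe, then $(a_i+cs_q)$ is $(q+1)$-safe for some $c\in\{0,1\}$.

Put $U_u':=\langle s_{q+1},\ldots,s_u\rangle$. If $s_q\in U'_u$, then $U'_u=U_u$ and the condition at $u$ holds for either $c$. The spaces $U'_u$ not containing $s_q$, starting with $U'_q=0$, form a chain. Their union $U'$ is a subspace which does not contain $s_q$. We may assume that some entry lies in some $U_u$; let $a_1$ do so for the least $u$. Choose $c$ with $a_1+cs_q\notin U'$.

Suppose that $s_q\notin U'_u$, so that $\dim U'_u=\dim U_u-1$. If $a_i+cs_q\in U'_u$, then $a_i\in U_u$. Moreover, if $U_u$ contains any entry then it contains $a_1$, whereas $a_1+cs_q\notin U'_u$. So the number of new entries in $U'_u$ is either zero or less than the number of old entries in $U_u$. This proves the claim.
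\end{proof}

\begin{lemma}\label{lem:infinite-case}
If $S_{r_0}$ is infinite for some $r_0\geq1$, then $\Gamma$ has an ultra-fat $K_\omega$ minor.
\end{lemma}

\begin{proof}
An element of $S_{r_0}$ moves some vertex by at most $2r_0$, so it is conjugate in $G$ into a fixed finite ball. These elements thus have bounded order, and so $D$ is an $\mathbb F_p$-vector space. For $n\geq1$, put
\[
r_n:=10^nr_0,\qquad H^n_t:=\langle S_{r_n}(t)\rangle,\qquad W^n_t:=H^n_t+\cdots+H^n_{t+3r_n}.
\]
An \emph{$n$-track} is a sequence $g(0),g(1),\ldots$ in $D$ with $g(t+1)-g(t)\in H^n_t$ for all $t$. If $s\in S_{r_n}(t)$, we can travel from $[a,t]$ to $[a+s,t]$ by a path of length at most $r_n$ to some $[a+s,u]$, followed by a segment of $(a+s)\cdot\rho$. Concatenate such journeys to get from $[g(t),t]$ to $[g(t+1),t]$, and continue to $[g(t+1),t+1]$. We call this walk \emph{step $t$} of the track. Each of its vertices is within distance $r_n/2$ of a vertex $[a,t']$ with $a\in g(t)+H^n_t$ and $|t'-t|\leq r_n$. In particular, its heights are within $2r_n$ of $t$.

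Let $l<n$, and suppose that step $t$ of an $n$-track $g$ comes within distance $r_n/3$ of step $u$ of an $l$-track $g'$. We claim that
\begin{equation}\label{eq:collision}
g(\tau)-g'(\tau)\in W^n_\tau\quad\text{for some $\tau$ with}\quad \tau\leq t,u\leq\tau+3r_n .
\end{equation}
Indeed, the corresponding vertices $[a,t']$ and $[b,u']$ are at distance at most $r_n/3+r_n/2+r_l/2\leq r_n$. Hence $b-a\in H^n_{t'}$ and $|t'-u'|\leq r_n$. If $\tau$ is the least of $t,t',u,u'$, then all four are at most $\tau+3r_n$, and $g(\tau)\equiv a\equiv b\equiv g'(\tau)$ modulo $W^n_\tau$.

We now construct an $n$-track $g_n$ for every $n$, letting time run forwards. For $g_n$, safety refers to Lemma~\ref{lem:evasion} applied to the spaces $H^n_t$ with $d=(3r_n+1)v(r_n)$. Thus a list which is safe at time $t$ has no entry in $W^n_t$. Once activated, $g_n$ has finitely many \emph{obstacles}, which are $l$-tracks with $l<n$ and always include $g_1,\ldots,g_{n-1}$. Its list at time $t$ consists of the differences $g_n(t)-g(t)$ with its obstacles $g$. At each time the active tracks choose their next values in order of index. Since $H^l_t\leq H^n_t$ for $l<n$, Lemma~\ref{lem:evasion}(2) allows each to keep its list safe.

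Stage $n$ begins by activating $g_n$. We take it to be constant up to the present time, with a value which makes its list safe, using Lemma~\ref{lem:evasion}(3). Let $V_n$ be the union of its steps from some later time onwards. We choose this time at least $3r_n$ after activation, and so late that $V_n$ is at least $r_n$ higher than all existing links. By \eqref{eq:collision}, we have $d(V_l,V_n)>r_n/3$ for $l<n$.

Next we build $L_{in}$ for each $i<n$ in turn. Wait until a time $t$ which is after the start of $V_n$ and exceeds the heights of all existing links, and put $t_1:=t+3r_n$. Let $\pi$ be a finite connected subgraph containing $[a,t_1]$ for all $a\in\{g_i(t),g_n(t)\}+W^n_t$. Only boundedly many steps of $g_1,\ldots,g_n$ can reach within $r_n$ of the heights attained by $\pi$, and whatever choices are made later, these steps lie in a finite set which is already determined. Hence all but finitely many $s\in D$ have the following two properties:
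\begin{itemize}
\item $s\cdot\pi$ is at distance at least $r_n$ from the existing links and from $V_1,\ldots,V_n$, however these continue;
\item for each $j\leq n$, the list of $g_j$ stays safe at time $t$ when the tracks $g_l\pm s$, for $l<j$, are added to its obstacles.
\end{itemize}
As $S_{r_0}$ is infinite, some such $s$ lies in $S_{r_0}(t_2)$ with $t_2>t_1$. Keep the additional obstacles until time $t_2$, and then discard them. Let $L_{in}$ be the union of $s\cdot\pi$ and, for $j=i,n$, steps $t_1,\ldots,t_2-1$ of the track $g_j+s$ and a path of length at most $2r_0$ from $[g_j(t_2)+s,t_2]$ to $[g_j(t_2),t_2]\in V_j$.

This link is finite and connected. By the choice of $t$ and $s$, it is at distance at least $r_n$ from all earlier links. Let $l\leq n$ differ from $i$ and $n$, and let $j\in\{i,n\}$. Throughout $[t,t_2]$, the track $g_j+s$ is an obstacle for $g_l$ if $l>j$, and $g_l-s$ is an obstacle for $g_j$ if $l<j$. In either case, \eqref{eq:collision} shows that the steps of $g_j+s$ which we used are more than $r_i/3$ from $V_l$. The two short paths are within $2r_0$ of $V_i\cup V_n$. Thus
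\[
d(L_{in},V_l)\geq r_i/3-2r_0\geq r_i/10 .
\]
Later branch sets avoid $L_{in}$ by their choice of starting time, so the model is ultra-fat.
\end{proof}

Lemmas~\ref{lem:finite-case} and~\ref{lem:infinite-case} together prove Theorem~\ref{thm:torsion}. We return to the statements of the introduction.

\main*

\begin{proof}
One direction is Lemma~\ref{lem:monotone}. Suppose that $\Gamma$ is not quasi-planar. If $\Gamma$ is accessible, then Proposition~\ref{prop:parts} and Theorem~\ref{thm:one-ended} give a quasi-isometrically embedded subgraph with an ultra-fat $K_\omega$ minor. Otherwise, $\Gamma$ is quasi-isometric to a finitely generated group, which is inaccessible because accessibility is a quasi-isometry invariant of graphs of bounded degree. This group has an ultra-fat $K_\omega$ minor by Theorems~\ref{thm:dunwoody} and~\ref{thm:torsion}. In both cases we conclude by Lemma~\ref{lem:monotone}.
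\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Lemma~\ref{lem:monotone} gives $(1)\Rightarrow(2)$, and $(2)\Rightarrow(3)\Rightarrow(4)$ are clear. If (4) holds, then $\Gamma$ is quasi-planar by Theorem~\ref{thm:main}, and a quasi-planar finitely generated group is virtually planar by \cite[Cor.~D]{MacA}.
\end{proof}

\section{Drawing an inaccessible graph}\label{sec:drawing}

In this final section we prove Theorem~\ref{thm:counter}. We construct a sequence of cubic quasi-trees, show that all of them are $2$-planar, and pass to the limit.

\subsection{A folding sequence}

We define finite groups $D_k$, $E_k$, and $M_k$ such that $D_k$ has index two in both $E_k$ and $D_{k+1}$, together with integers satisfying
\[
m_2=12,\qquad b_k=4m_k16^{m_k},\qquad n_k\geq10b_k,\qquad 4\mid n_k,\qquad m_{k+1}=n_kb_k .
\]
All three sequences of integers are increasing. Start with $D_1=1$, $E_1=\Z/2\Z$, and $D_2=\Z/2\Z\leq E_2=\Z/4\Z$.

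For $k\geq2$, the amalgam $E_{k-1}*_{D_{k-1}}D_k$ has the finite normal subgroup $D_{k-1}$, with infinite dihedral quotient. It therefore has an infinite cyclic normal subgroup $\langle w\rangle$ of finite index. Let $M_k$ be its quotient by $\langle w^{4j}\rangle$ for a large $j$. Then $E_{k-1}$ and $D_k$ embed in $M_k$, generate it, and meet in $D_{k-1}$. The group $M_k/D_{k-1}$ is dihedral of order $2n_k$, where $n_k$ is as required if $j$ is large enough. So $M_k$ acts on an $n_k$-cycle, with $D_k$ the stabiliser of a vertex and $E_{k-1}$ the stabiliser of an incident edge. Define $D_{k+1}\leq E_{k+1}\leq M_k$ to be the stabilisers of the sets of two and four equally spaced vertices, respectively, which contain this vertex.

Now fix $N\geq2$, and define groups $G_k=G_k^N$ by
\[
G_N:=M_N*_{D_N}E_N,\qquad G_k:=M_k*_{E_{k+1}}G_{k+1}\quad(2\leq k<N).
\]
By downward induction, $G_k$ is generated by $M_k$ and $E_k$, and these meet in $D_k$. Indeed, for $k<N$ they generate a subgroup containing both $E_{k+1}$ and $\langle E_k,D_{k+1}\rangle=M_{k+1}$, and
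\[
M_k\cap E_k=E_{k+1}\cap M_{k+1}\cap E_k=D_{k+1}\cap E_k=D_k .
\]

Let $Y_k=Y_k^N$ be the following connected cubic graph on the vertex set $G_k/D_k$. The vertices in each coset $gM_k$ form a copy of the $n_k$-cycle above, which we call a \emph{rim}. Thus the rim edges are the cosets of $E_{k-1}$. The two vertices in each coset $gE_k$ are joined by an edge, which we call a \emph{spoke}. Let $Q_k$ be obtained from $Y_k$ by contracting the rims, and let $\bar Y_k$ be obtained by contracting the spokes. For the moment we allow loops and parallel edges, and count them as cycles.

\begin{lemma}\label{lem:sheets}
The graph $Q_N$ is a tree. For $k<N$, the following hold.
\begin{enumerate}
\item $Q_k$ is an edge-disjoint union of copies of $\bar Y_{k+1}$, called \emph{sheets}, and the incidence graph of sheets and vertices of $Q_k$ is a tree.
\item Each rim of $Y_k$ belongs to $n_k/4$ sheets. The four spokes of any one of these sheets at that rim are equally spaced around it.
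\item $Q_k$ has girth at least $n_{k+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The barycentric subdivision of $Q_N$ is the Bass--Serre tree of $G_N$. For $k<N$, the base sheet consists of the spokes $hE_k$ and rims $hM_k$ with $h\in G_{k+1}$, and the other sheets are its translates. In $Y_{k+1}$, the coset $hE_k$ is a rim edge, and its half $hD_k$ ends on the spoke $hE_{k+1}$. In $Y_k$, the same coset is a spoke, and its end $hD_k$ lies on the rim $hM_k$. As $M_k\cap G_{k+1}=E_{k+1}$, this identifies the base sheet with $\bar Y_{k+1}$. The incidence graph is the Bass--Serre tree of $G_k$, which proves (1). Statement (2) follows from the definition of $E_{k+1}$.

A cycle of length $\ell$ in $Q_k$ lies in a sheet, so it comes from a cycle of $Y_{k+1}$ with $\ell$ rim edges and at most $\ell$ spokes. Either this is a rim, or its spokes form a closed trail in $Q_{k+1}$. Now (3) follows by downward induction.
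\end{proof}

In particular, all these graphs are simple. Within a sheet, a rim edge of $Y_{k+1}$ represents a spoke of $Y_k$, and a spoke of $Y_{k+1}$ represents a rim of $Y_k$.

\subsection{Spreading out the crossings}

Our induction requires control over both the crossings and the boundary of a drawing.

\begin{definition}[Good drawing]
A drawing of a finite part of $Y_k$ is \emph{good} if all its crossings lie in pairwise disjoint closed discs, called \emph{windows}, with the following properties. Each edge meets at most one window. Each window meets the drawing in at most three segments of distinct edges, running from boundary to boundary, any two of which cross at most once. These edges are either all spokes or all rim edges.
\end{definition}

In a good drawing, each edge has at most two crossings.

\begin{definition}[Piece]
Let $\Sigma$ be a nonempty finite set of spokes of $Y_k$ which forms a subtree of $Q_k$. Deleting the ends of these spokes cuts the rims which they meet into at most $2|\Sigma|$ paths, called \emph{arcs}. If every arc has at least $n_k/5$ vertices, we call the remaining graph a \emph{piece} of \emph{size} $|\Sigma|$. At each end of each arc we retain half of the rim edge which led to a deleted vertex. These half-edges are the \emph{terminals} of the piece.
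\end{definition}

\begin{proposition}\label{prop:drawing}
Let $2\leq k\leq N$, and let $X$ be a disjoint union of pieces of copies of $Y_k$, of total size at most $m_k$. Place the free ends of the terminals at distinct points on the boundary of a disc, in any order. Then every finite subgraph $W\subseteq X$ containing the arcs and terminals has a good drawing in the disc which respects these positions.
\end{proposition}

\begin{proof}
The \emph{depth} of $W$ is the largest distance in $Q_k$ from a rim meeting $W$ to the subtree $\Sigma$ defining its piece. We use downward induction on $k$, and for fixed $k$ induction on the depth. We may draw more than $W$ and erase the excess afterwards.

\smallskip
\emph{Step 1: untangling the arcs.} View the disc as a rectangle with all terminals on its bottom side, and draw upwards. The unfinished edges meet a horizontal line in a sequence of \emph{items} of two kinds. A \emph{strand} is a single rim edge at one end of the undrawn part of an arc. A \emph{tooth} is a pair of neighbouring rim edges, at the two ends of the undrawn part of one arc or rim. If there are $a\leq2m_k$ arcs, then we start with $2a$ strands.

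A strand can pass the item to its right as follows. It crosses the one or two edges of that item inside a new window. Each of the two or three edges involved then ends at its next vertex, and is succeeded by the following rim edge. At each of these vertices we also draw the spoke, together with its other end, whose two rim edges form a new tooth. The moving strand places its new tooth on its left. A crossed strand does likewise, and a crossed tooth places one on each of its outer sides, so that its own two edges remain neighbours. No further crossings are needed. The move creates at most three items, all to the left of the moving strand.

Take each arc in turn, move its left strand until it is next to its right strand, and from then on regard the two as a tooth. This multiplies the number of items by at most four. In the end there are only teeth, and at most $2a4^a\leq b_k$ of them.

Every vertex drawn at the end of a crossed edge created a tooth. Thus no arc or rim has had more than $b_k+1<n_k/5$ vertices drawn, and we never run out of vertices. In each piece, the rims met so far, together with $\Sigma$ and the spokes drawn, form a subtree of $Q_k$ with at most $b_k$ vertices. By Lemma~\ref{lem:sheets}, no other spoke joins two of these rims. In particular, each new tooth did lie on a previously untouched rim.

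Now close up every tooth by drawing the rest of its arc or rim as a cap, with the remaining spokes pointing upwards and left \emph{loose}. This creates no crossings. All arcs are now drawn, every window so far contains only rim edges, and the loose spokes end on the boundary of an empty disc $\Delta$. If $W$ has depth zero, we are done. If $k=N$, then each loose spoke leads to its own tree of cycles, whose finite subgraphs are outerplanar, and again we are done.

\smallskip
\emph{Step 2: passing to $Y_{k+1}$.} In each piece, let $B$ be the set of rims met in Step 1. Consider a sheet which meets $B$. By Lemma~\ref{lem:sheets}(1), it does so in a connected set, which is a set $\Sigma'$ of at most $b_k$ spokes of $Y_{k+1}$. The ends of these spokes induce a connected subgraph of $Y_{k+1}$. Since $Q_{k+1}$ has girth greater than $b_k$, the set $\Sigma'$ forms a subtree of $Q_{k+1}$, and this subgraph meets each rim in a path or not at all. The complementary arcs have at least $n_{k+1}-2b_k\geq n_{k+1}/5$ vertices. So $\Sigma'$ defines a piece of $Y_{k+1}$, whose terminals are the loose spokes belonging to this sheet.

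Let $X'$ be the disjoint union of all these pieces. By Lemma~\ref{lem:sheets}(2), its total size is at most $n_kb_k=m_{k+1}$. Each spoke of $X'$ represents an undrawn rim $C$ of $Y_k$. Let $\Sigma_C$ consist of the four spokes of the sheet at $C$, and call the component of $Y_k-\Sigma_C$ containing $C$ its \emph{branch}. By Lemma~\ref{lem:sheets}(1), the branches partition the undrawn vertices of $X$. The undrawn edges outside the branches are the spokes represented by the rim edges and terminals of $X'$.

By induction on $k$, there is a good drawing in $\Delta$ of a finite subgraph of $X'$ which continues the loose spokes. We choose it to contain every spoke whose branch meets $W$, together with the four rim edges or terminals adjacent to that spoke. Adding windows if necessary, we may assume that every spoke in this drawing meets one. The windows containing rim edges of $Y_{k+1}$ become windows containing spokes of $Y_k$, and we keep them.

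\smallskip
\emph{Step 3: opening the other windows.} Erase all the spokes of $X'$ from this drawing, so that their windows become empty. Let $uv$ be one which represents a rim $C$ whose branch meets $W$. Detach the two edges at $u$ from each other, and prolong them side by side along the erased spoke until just before its window. Do the same at $v$. These four edges are the spokes in $\Sigma_C$. Draw their four ends on $C$ here, and lead the eight rim edges at these vertices to the boundary of the window. None of this creates a crossing.

The star $\Sigma_C$ defines a piece of $Y_k$ of size four, because its arcs have at least $n_k/4-1\geq n_k/5$ vertices. The undrawn part of the branch of $C$ lies in this piece, and our eight rim edges are among the terminals. Each window receives at most three such pieces, of total size at most $12\leq m_k$. In each of them, take the part of $W$ in the branch, together with all the arcs and terminals. This has smaller depth than $W$, since $C\notin B$ and $C$ separates the rest of its branch from $B$. Placing the unwanted terminals arbitrarily, we obtain by induction a good drawing inside the window, and we replace the window by the windows of that drawing.

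In Steps 2 and 3, each terminal continued an edge which had not yet met a window. Hence every edge meets at most one window, and we have a good drawing of $W$.
\end{proof}

\subsection{Passing to the limit}

We are ready to prove the last theorem of the introduction.

\counter*

\begin{proof}
The inclusions of $M_N$ and $E_N$ define a surjection $G^N_N\to G^{N+1}_N$, which induces surjections $G^N_k\to G^{N+1}_k$ for all $k\leq N$. Let $G_k^\infty$ be the direct limit, and put $G:=G_2^\infty$. This group is generated by the finite groups $M_2$ and $E_2$. Each $M_k$ embeds in $G^N_2$ for all $N\geq k$, and so it embeds in $G$. Define $\Gamma$ from $G$ just as $Y_2^N$ was defined from $G_2^N$. Then $\Gamma$ is connected and cubic, and $G$ acts transitively on its vertices with stabilisers conjugate to $D_2$.

Any finite set of equations in $G$ already holds in some $G^N_2$. Hence every finite subgraph of $\Gamma$ is isomorphic to a subgraph of some $Y_2^N$. There it lies in the piece defined by a single distant spoke, so it is $2$-planar by Proposition~\ref{prop:drawing}.

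Take such drawings along an exhaustion of $\Gamma$. After passing to a subsequence, we may assume that it is eventually constant whether any two given edges cross, and in which order the persistent crossings occur along each edge. Insert a vertex at each persistent crossing. Every finite subgraph of the resulting countable graph is planar, so the graph is planar \cite{DS}. Thus $\Gamma$ is $2$-planar.

On the other hand, $G$ contains the infinite locally finite group $\bigcup_kD_k$, and $\Gamma$ is quasi-isometric to $G$. By Theorem~\ref{thm:torsion} and Lemma~\ref{lem:monotone}, the graph $\Gamma$ has an ultra-fat $K_\omega$ minor and is not quasi-planar.

Finally, we have $G_k^\infty=M_k*_{E_{k+1}}G^\infty_{k+1}$ for every $k$. So $G$ is the fundamental group of a tree of groups with vertex groups $M_2,\ldots,M_{k-1},G_k^\infty$, in which $M_j$ is attached along $E_{j+1}$ to $M_{j+2}$, or to $G^\infty_k$ if $j+2\geq k$. Each edge group is finite and is a proper subgroup of both its vertex groups. Thus $G$ has reduced splittings over finite groups with arbitrarily many edges, and it is inaccessible.
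\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} S.~Albrechtsen and J.~Davies, \emph{Counterexample to the conjectured coarse grid theorem}, arXiv:2508.15342.

\bibitem{AH} S.~Albrechtsen and M.~Hamann, \emph{A coarse Halin grid theorem with applications to quasi-transitive, locally finite graphs}, arXiv:2507.12973.

\bibitem{BCG} I.~Benjamini, N.~Curien, and A.~Georgakopoulos, \emph{The Liouville and the intersection properties are equivalent for planar graphs}, Electron. Commun. Probab. \textbf{17} (2012).

\bibitem{BS} I.~Benjamini and O.~Schramm, \emph{Harmonic functions on planar and almost planar graphs and manifolds, via circle packings}, Invent. Math. \textbf{126} (1996).

\bibitem{Bow} B.~H. Bowditch, \emph{Planar groups and the Seifert conjecture}, J. Reine Angew. Math. \textbf{576} (2004).

\bibitem{BEE} N.~Bowler, C.~Elbracht, J.~Erde, J.~P. Gollin, K.~Heuer, M.~Pitz, and M.~Teegen, \emph{Ubiquity in graphs II: Ubiquity of graphs with nowhere-linear end structure}, arXiv:1809.00602.

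\bibitem{CJ} A.~Casson and D.~Jungreis, \emph{Convergence groups and Seifert fibered $3$-manifolds}, Invent. Math. \textbf{118} (1994).

\bibitem{DS} G.~A. Dirac and S.~Schuster, \emph{A theorem of Kuratowski}, Indag. Math. \textbf{16} (1954).

\bibitem{DunF} M.~J. Dunwoody, \emph{Folding sequences}, Geom. Topol. Monogr. \textbf{1} (1998), 139--158.

\bibitem{DunG} M.~J. Dunwoody, \emph{An inaccessible graph}, in: Random walks, boundaries and spectra, Progr. Probab. \textbf{64}, Birkh\"auser, 2011.

\bibitem{EG} L.~Esperet and U.~Giocanti, \emph{Coarse geometry of quasi-transitive graphs beyond planarity}, Electron. J. Combin. \textbf{31} (2024), P2.41.

\bibitem{EGL} L.~Esperet, U.~Giocanti, and C.~Legrand-Duchesne, \emph{The structure of quasi-transitive graphs avoiding a minor with applications to the domino problem}, J. Combin. Theory Ser. B \textbf{169} (2024).

\bibitem{Gab} D.~Gabai, \emph{Convergence groups are Fuchsian groups}, Ann. of Math. \textbf{136} (1992).

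\bibitem{GP} A.~Georgakopoulos and P.~Papasoglu, \emph{Graph minors and metric spaces}, Combinatorica \textbf{45} (2025).

\bibitem{HK} P.~Hall and C.~R. Kulatilaka, \emph{A property of locally finite groups}, J. London Math. Soc. \textbf{39} (1964).

\bibitem{Kar} M.~I. Kargapolov, \emph{On a problem of O.~Yu.~Schmidt}, Sibirsk. Mat. Zh. \textbf{4} (1963).

\bibitem{MMS} J.~M. Mackay, J.~P. MacManus, and D.~Spriano, \emph{Almost planar finitely presented groups}, arXiv:2605.03040.

\bibitem{MacA} J.~P. MacManus, \emph{Accessibility, planar graphs, and quasi-isometries}, arXiv:2310.15242.

\bibitem{MacF} J.~P. MacManus, \emph{Fat minors in finitely presented groups}, arXiv:2408.10748.

\bibitem{MacM} J.~P. MacManus, \emph{Minor exclusion and planar rigidity}, arXiv:2610.12576.

\bibitem{Tho} C.~Thomassen, \emph{The Hadwiger number of infinite vertex-transitive graphs}, Combinatorica \textbf{12} (1992).

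\bibitem{TW} C.~Thomassen and W.~Woess, \emph{Vertex-transitive graphs and accessibility}, J. Combin. Theory Ser. B \textbf{58} (1993).

\bibitem{Tuk} P.~Tukia, \emph{Homeomorphic conjugates of Fuchsian groups}, J. Reine Angew. Math. \textbf{391} (1988).

\bibitem{Woe} W.~Woess, \emph{Random walks on infinite graphs and groups}, Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
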